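\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]

\title[Diffusion for the random displacement model]{Quantum diffusion up to
stretched exponential times for the random displacement model at weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a crystal in dimension two or three whose atoms undergo independent
Gaussian displacements of small size $\lambda$. Under a generic assumption, and in
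a fixed energy interval above the bottom of the unperturbed spectrum, we prove
that the averaged quantum evolution is diffusive up to times
$\exp(\lambda^{-\kappa})$, with the diffusion matrix of the linear Boltzmann
equation. We also prove a local law for the resolvent down to the scale
$\exp(-\lambda^{-\kappa})$, hence a stretched exponential lower bound on the
localization length.
\vskip.3cm\noindent\textsc{R\'esum\'e.}
Pour de petits d\'eplacements gaussiens de taille $\lambda$, en dimension deux ou
trois, l'\'evolution quantique moyenne est diffusive jusqu'\`a des temps
$\exp(\lambda^{-\kappa})$. On minore aussi la longueur de localisation par une
exponentielle \'etir\'ee.
\end{abstract}
\setcounter{section}{-1}
\maketitle

\section{Introduction}

Let $d\in\{2,3\}$. The operator studied in this paper is
\begin{equation}\label{model}
H=H_{\lambda,\omega}=-\Delta+p+\sum_{\gamma\in\Z^d}q(\cdot-\gamma-\lambda\omega_\gamma)
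\quad\text{on }L^2(\R^d),
\end{equation}
under the following standing assumptions.
\begin{description}
\item[(H.0.0)] $p$ is bounded, real and $\Z^d$-periodic.
\item[(H.0.1)] $q$ is real and belongs to $C^2_c(\R^d)$.
\item[(H.0.2)] The $\omega_\gamma$ are independent standard Gaussian vectors in
$\R^d$, each conditioned on $|\lambda\omega_\gamma|\le1$.
\item[(H.0.3)] $\lambda>0$ is small.
\end{description}
The conditioning only serves to keep the potential bounded. Let $H_0$ be the
periodic operator obtained for $\omega=0$, let $E_0$ be the bottom of its spectrum
and $\varphi_0$ its positive periodic ground state, normalized on a unit cell. Set
\[
v(q)=-\int_{\R^d}\nabla q\,\varphi_0^2 .
\]
For regularly distributed displacements in a fixed strictly convex set, Ghribi and
Klopp \cite{GK} proved that $v(q)\ne0$ implies localization at the bottom of the
spectrum for small $\lambda$. They also showed that this condition is generic among
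small $q$ when $p$ is not constant. The states they localize are created by the
disorder below $E_0$. We address the complementary question of what weak
displacements do to the Bloch waves above $E_0$.

Let $\chi_\gamma$ be the indicator of the unit cube centered at $\gamma$, and let
$\|\cdot\|_2$ and $\|\cdot\|_1$ be the Hilbert--Schmidt and trace norms. For
$g\in C_c^\infty(\R)$, the averaged distribution of the particle at time $T$ is
\[
\mathsf P_T(\gamma)=\frac1T\int_0^\infty e^{-t/T}\,
\E\|\chi_\gamma e^{-itH}g(H)\chi_0\|_2^2\,dt .
\]
Throughout, $\kappa=10^{-4}$. Here is a special case of our results.

\begin{Th}\label{th0}
Assume $v(q)\neq0$. There is $E_1>E_0$, independent of $\lambda$, such that for
every nonzero $g\in C_c^\infty((E_0,E_1))$ there is $\sigma_g>0$ with
\[
\sum_{\gamma}|\gamma|^2\,\mathsf P_T(\gamma)=(\sigma_g+o(1))\,\lambda^{-2}T
\qquad\text{as }\lambda\to0,
\]
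uniformly for $\lambda^{-2-\kappa}\le T\le\exp(\lambda^{-\kappa})$.
\end{Th}

We also identify the limiting profile with that of the heat equation, and we show
that eigenfunctions at these energies, if there are any, are spread over a
stretched exponentially large volume. For $d=2$, the scaling theory \cite{AALR}
predicts that diffusion stops at times $\exp(c\lambda^{-2})$, so the form of the
time range is the expected one. We have not tried to optimize $\kappa$. We do not
reach infinite times for $d=3$, we do not determine the spectral type, and the proof
uses the Gaussian law.

Earlier work on \eqref{model} in dimension $d\ge2$ mainly concerns localization:
in the semiclassical regime \cite{K}, at weak disorder \cite{GK}, and for reflection
symmetric $q$ \cite{KLNS}.

Transport at weak coupling $\lambda$ has been studied for other random potentials.
The linear Boltzmann equation was derived at times of order $\lambda^{-2}$ by Spohn
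\cite{S} and by Erd\H{o}s and Yau \cite{EY}. Erd\H{o}s, Salmhofer and Yau \cite{ESY}
proved diffusion for $d\ge3$ at times $\lambda^{-2-\epsilon}$, with a small
$\epsilon>0$. Black, Drogin and Hern\'andez \cite{BDH} obtained time averaged
diffusion on scales of this type for the Gaussian Anderson model in $d\ge2$. The
lower bounds on the localization length in \cite{SSW,C,BDH} are fixed powers of
$\lambda^{-1}$. We know of no earlier proof of diffusion beyond such powers for a
weakly disordered Schr\"odinger operator with a static potential. Two recent
preprints \cite{O2,O3} treat the lattice Anderson model with uniform potential. They
assert pure point spectrum for $d=2$, and absolutely continuous spectrum at weak
disorder for $d\ge3$; these are statements on the spectral type. For random band
matrices, much longer scales have been reached \cite{YY,DYYY}, including exponential
lower bounds on the localization length in the plane \cite{LY}.

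We switch on the disorder by a Brownian motion while removing a matching absorption.
This is the method of characteristics of random matrix theory \cite{SW}, used for
band matrices in \cite{YY,DYYY}. The two-point function then solves a Riccati
equation up to errors. The equation amplifies a general error by a power of the
ratio of the time scales, which would limit the argument to polynomial times. As
in \cite{YY}, the remedy comes from the Ward identity. We use it to bound all errors,
drift and martingale alike, relative to a Dirichlet form. Such errors are not
amplified; they only add up over the dyadic time scales. Relative estimates for a
Dirichlet form made of Green functions also appear, for a different purpose, in
\cite{O2}. Together with a matrix martingale inequality and a bound on the mass
carried by sparse sets, this closes the argument at the level of two resolvents,
without diagrams.

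\section{The main results}

\subsection{The assumptions}
Let $e(\theta)$, $\theta\in\R^d/2\pi\Z^d$, be the lowest Floquet eigenvalue of $H_0$,
and $\varphi_\theta$ a corresponding Bloch wave, normalized on a unit cell. Put
\[
F_E=\{e=E\},\qquad
w(\theta,\theta')=\Big|\int_{\R^d}\nabla q\,\overline{\varphi_\theta}\,\varphi_{\theta'}\Big|^2 .
\]
Fix a compact interval $I$. We assume the following for all $E\in I$.
\begin{description}
\item[(H.1.1)] $E$ lies strictly below the second band of $H_0$, $\nabla e\ne0$ on
$F_E$, and $\nabla e/|\nabla e|$ is a diffeomorphism from $F_E$ onto the unit sphere.
\item[(H.1.2)] For no $\theta\in F_E$ does $w(\theta,\cdot)$ vanish identically on $F_E$.
\end{description}
Let $\mu$ be the surface measure on $F_E$ divided by $(2\pi)^d|\nabla e|$. Then
$n(E)=\mu(F_E)$ is the density of states of $H_0$. The collision operator on
$L^2(\mu)$ and the diffusion matrix are
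\begin{gather*}
\mathcal Lf(\theta)=2\pi\int w(\theta,\theta')\big(f(\theta)-f(\theta')\big)d\mu(\theta'),\\
D_{ij}(E)=n(E)^{-1}\langle\partial_ie,\mathcal L^{-1}\partial_je\rangle .
\end{gather*}
Since $F_E$ is connected and $w$ is analytic, $w>0$ almost everywhere. So $0$ is a
simple isolated eigenvalue of $\mathcal L$. As $\int\nabla e\,d\mu=0$, the matrix
$D(E)$ is well defined and positive definite.

\subsection{The results}
We assume (H.0) and (H.1). Constants $c,C>0$ depend only on $p,q,I$. All statements
are uniform in
\begin{equation}\label{range}
E\in I,\qquad \tfrac12\exp(-\lambda^{-\kappa})\le\eta\le\lambda^{2+\kappa}.
\end{equation}
An event has \emph{overwhelming probability} if its probability is at least
$1-\exp(-c\lambda^{-2\kappa})$ for small $\lambda$.

\subsubsection{The local law}
\begin{Th}\label{th1}
For fixed $E,\eta$, with overwhelming probability,
\[
\big\|\chi_0\big((H-E-i\eta)^{-1}-(H_0-E-i0)^{-1}\big)\chi_0\big\|_2\le\lambda^\kappa .
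\]
\end{Th}

\subsubsection{The localization length}
\begin{Cor}\label{cor}
With overwhelming probability, every normalized eigenfunction $\psi$ of $H$ with
eigenvalue in $I$ satisfies
\[
\|\chi_\gamma\psi\|^2\le C\exp(-\lambda^{-\kappa})\quad\text{for all }
|\gamma|\le\exp(\lambda^{-\kappa}).
\]
\end{Cor}

\subsubsection{Diffusion}
Set $\mathsf p(\gamma)=\frac\eta\pi\E\|\chi_\gamma(H-E-i\eta)^{-1}\chi_0\|_2^2$.

\begin{Th}\label{th2}
As $\lambda\to0$, for every $\xi\in\R^d$,
\[
\sum_\gamma e^{i\lambda\sqrt{2\eta}\,\xi\cdot\gamma}\mathsf p(\gamma)\to
\frac{n(E)}{1+\xi\cdot D(E)\xi},\qquad
\lambda^2\eta\sum_\gamma|\gamma|^2\mathsf p(\gamma)\to n(E)\Tr D(E).
\]
\end{Th}

\begin{Th}\label{th3}
Let $g$ be smooth and supported in $I$. As $\lambda\to0$, uniformly for
$\lambda^{-2-\kappa}\le T\le\exp(\lambda^{-\kappa})$,
\begin{align*}
\sum_\gamma e^{i\lambda T^{-1/2}\xi\cdot\gamma}\,\mathsf P_T(\gamma)&\to
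\int_I|g(E)|^2n(E)\int_0^\infty e^{-s}e^{-s\,\xi\cdot D(E)\xi}\,ds\,dE,\\
\frac{\lambda^2}T\sum_\gamma|\gamma|^2\,\mathsf P_T(\gamma)&\to
2\int_I|g(E)|^2n(E)\Tr D(E)\,dE .
\end{align*}
\end{Th}

\begin{Rem}
The proofs also apply to the Anderson model $H_0+\lambda\omega$ on $\ell^2(\Z^d)$,
where $H_0$ is the adjacency matrix and the $\omega_\gamma$ are scalar variables as in
(H.0.2). In the notation below, one takes $\mathfrak h=\C$, $Y=1$, and one Brownian
motion per site with $W^1=1$. Then $w\equiv1$. For $d=2$, (H.1) holds on every
compact interval in $\{0<|E|<4\}$.
\end{Rem}

\subsection{The validity of assumption (H.1)}
\begin{Pro}\label{valid}
Assumption (H.1) holds in each of the following cases:
\begin{itemize}
\item $v(q)\ne0$ and $I\subset(E_0,E_1)$, for some $E_1=E_1(p,q)>E_0$;
\item $p=0$, $I\subset(0,\pi^2)$ and $q=aq_0$, with $\int q_0\ne0$ and $a\neq0$ small.
\end{itemize}
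\end{Pro}
\begin{proof}
The eigenvalue $e(0)=E_0$ is simple, and $0$ is the unique minimum of $e$ and is non
degenerate \cite{KiSi}. This gives (H.1.1) just above $E_0$, and (H.1.2) follows from
$w(0,0)=|v(q)|^2$. In the second case, as $a\to0$, $F_E$ converges smoothly to a sphere
and $a^{-2}w$ converges uniformly to $|\theta-\theta'|^2|\hat q_0(\theta-\theta')|^2$.
\end{proof}
Theorem~\ref{th0} follows from Proposition~\ref{valid} and Theorem~\ref{th3}.

\section{The reduction to a Riccati equation}

From now on, the parameter $\eta$ of \eqref{range} is called $\eta_*$. We set
\[
\Theta=\lambda^{-\kappa},\qquad L=\lceil e^{3\Theta}\rceil,\qquad\Lambda=(\Z/L\Z)^d,
\]
and work on the torus $\R^d/L\Z^d$. The letters $x,y,z$ denote sites of $\Lambda$, and
$k\in[-\pi,\pi)^d$ is the dual variable. An intersection of $L^C$ events of overwhelming
probability has overwhelming probability.

\subsection{The Brownian flow}
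Let $\Phi\in C_c^\infty(\R^d;\R^d)$ be the identity on the unit ball. Let $Q$ be a
centered cube, made of unit cells, containing the supports of all the
$q(\cdot-\Phi(b))$. With $\mathfrak h=L^2(Q)$, the formula
$(Y\phi)_x=|Q|^{-1/2}\phi(\cdot+x)|_Q$ defines an isometry into
$\ell^2(\Lambda;\mathfrak h)$. Functions on $\Lambda$, operators on $\mathfrak h$, and
sequences of such operators act block diagonally on this space. Transposes refer to
the usual complex conjugation.

Let $B_x(t)$, $0\le t\le\lambda^2$, be independent Brownian motions in $\R^d$, with
filtration $\mathcal F_t$. Put
\[
H(t)=-\Delta+p+\sum_x\E\big[q(\cdot-x-\Phi(B_x(\lambda^2)))\,\big|\,\mathcal F_t\big].
\]
Then $dH=Y^*(\sum_iW_i\,dB_i)Y$, where $i=(z,j)\in\Lambda\times\{1,\dots,d\}$ and $W_i$ is
a real multiplication operator in the block $z$. With $W^j=-|Q|\partial_jq$,
\begin{equation}\label{W}
\begin{gathered}
\|W_{z,j}(t)-W^j\|+\|H(t)-H_0\|\le C(\lambda+\max_x|B_x(t)|),\\
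\|H(0)-H_0\|\le C\lambda^2 .
\end{gathered}
\end{equation}

Let $M$ be the $(0,0)$ block of $Y(H_0-E-i0)^{-1}Y^*$ in infinite volume; the limit exists
by section~\ref{periodic}. With $\psi_\theta=|Q|^{-1/2}\varphi_\theta|_Q$, set
\[
\rho=\im M=\pi\int|\psi_\theta\rangle\langle\psi_\theta|\,d\mu,\qquad
S(X)=\sum_jW^jXW^j .
\]
Then $\Tr\rho=\pi n(E)$ and, for $\theta$ near $F_E$,
\begin{equation}\label{rate}
\beta(\theta):=\langle\psi_\theta,S(\rho)\psi_\theta\rangle=\pi\int w(\theta,\theta')d\mu(\theta')\ge c .
\end{equation}
The flow is
\[
\mathcal H_t=H(t)-E-i\eta_*-(\lambda^2-t)Y^*S(M)Y,\qquad G=G(t)=Y\mathcal H_t^{-1}Y^*.
\]
It starts from a periodic operator and ends at the resolvent to be studied. We write
\begin{gather*}
\eta_t=\eta_*+\lambda^2-t,\qquad \ell_t=\lambda^{-1}\eta_t^{-1/2},\qquad
\Gamma_t=\eta_*+(\lambda^2-t)S(\rho),\\
\nu_t=\Tr(\rho\Gamma_t)\asymp\eta_t,\qquad u_t=\Gamma_t/\nu_t,\qquad h_{xy}=\|G_{xy}\|_2,
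\end{gather*}
and often omit the index $t$. Note that $\int_0^{\lambda^2}dt/\eta_t\le\Theta$. We have
$G^\top=G$ and the Ward identity
\begin{equation}\label{ward}
G\Gamma G^*=G^*\Gamma G=\im G .
\end{equation}
It\^o's formula gives
\begin{equation}\label{ito}
dG=-\sum_iGW_iG\,dB_i+G\mathcal EG\,dt,\qquad
\mathcal E_z=\sum_jW_{z,j}G_{zz}W_{z,j}-S(M).
\end{equation}

\subsection{The two-point operator}
Let $\mathfrak a$ be the Hilbert space of pairs $a=(X,c)$, with $X$ Hilbert--Schmidt on
$\mathfrak h$ and $c\in\C$. In products of operators, $a$ stands for $X+c$; thus
$\Gamma,u\in\mathfrak a$. We use the bilinear form $(a',a)=\Tr(X'^\top X)+c'c$. For $Z$ of trace
class, put $\widehat Z=(Z,\Tr Z)$, so that $(a,\widehat Z)=\Tr(a^\top Z)$. Let $S$ act on
$\mathfrak a$ by $(X,c)\mapsto(S(X),0)$. Define $S_t$ on $\ell^2(\Lambda;\mathfrak a)$ in the
same way, using $W_{z,j}(t)$ in the block $z$. The operators $T$ and $T'$ on
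$\ell^2(\Lambda;\mathfrak a)$ have the blocks
\[
T_{xy}a=(G_{xy}\,a\,G_{xy}^*)^\wedge,\qquad T'_{xy}a=(G_{xy}\,a\,G_{yx})^\wedge,
\]
of norm at most $2h_{xy}^2$. Since $G^\top=G$, all these operators are symmetric for the
bilinear form. By \eqref{ito},
\begin{equation}\label{dT}
dT=\big(TS_tT+R[G\mathcal EG]\big)dt-\sum_iR[GW_iG]\,dB_i,
\end{equation}
where $R[Z]_{xy}a=(Z_{xy}aG_{xy}^*+G_{xy}aZ_{xy}^*)^\wedge$. The same equation holds for $T'$, with
$R'[Z]_{xy}a=(Z_{xy}aG_{yx}+G_{xy}aZ_{yx})^\wedge$.

Call an operator \emph{trivial} if it is block diagonal with blocks of the form
$r_x\otimes\hat\rho+\hat\rho\otimes r_x$. As $(\hat\rho,u)=1$, there is exactly one trivial
operator with a given value on the constant sequence $u$. For symmetric $R$, let
$R^\natural$ be the operator that differs from $R$ by a trivial one and annihilates $u_t$.
Decompose $a,b\in\ell^2(\Lambda;\mathfrak a)$ as
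\begin{equation}\label{dec}
a=fu_t+a^\perp,\quad b=gu_t+b^\perp,\qquad f_x=(\hat\rho,a_x),\quad g_x=(\hat\rho,b_x).
\end{equation}
Since $(R^\natural fu)_x=\sum_y(f_y-f_x)R_{xy}u$, we get
\begin{equation}\label{nat}
\begin{split}
(b,R^\natural a)=\sum_{x,y}\Big[&(b_x^\perp,R_{xy}a_y^\perp)+(f_y-f_x)(b_x^\perp,R_{xy}u)\\
&+(g_x-g_y)(u,R_{xy}a_y^\perp)+\tfrac12(g_x-g_y)(f_y-f_x)(u,R_{xy}u)\Big].
\end{split}
\end{equation}
Put $\widetilde T=T^\natural+\nu^{-1}\hat\rho\otimes\hat\rho$, so that $\widetilde T_t\Gamma_t=\hat\rho$. Since
$\partial_t\Gamma_t=-S\hat\rho$, the differential $d\widetilde T-\widetilde TS\widetilde T\,dt$ annihilates
$\Gamma_t$. The space of trivial operators does not depend on $t$. Hence
\begin{equation}\label{ric}
d\widetilde T=\widetilde TS\widetilde T\,dt+\big(dT-\widetilde TS\widetilde T\,dt\big)^\natural .
\end{equation}
With $c_{xy}=\|\Gamma^{1/2}G_{xy}\Gamma^{1/2}\|_2^2$, formula \eqref{nat} also gives
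\begin{equation}\label{dir}
\frac1{2\nu}\sum_{x,y}c_{xy}(g_x-g_y)(f_x-f_y)=\sum_xg_xf_x-\nu\,(gu,\widetilde Tfu).
\end{equation}
Errors will be measured in the seminorms
\[
\|a\|_t^2=[f]_t^2+\|a^\perp\|^2,\qquad [f]_t^2=\sum_km_t(k)|\check f(k)|^2,\qquad
m_t(k)=\min(\ell_t^2|k|^2,1),
\]
where $\check f$ is the unitary Fourier transform. Note that $\|a\|_t\le C\|a\|$.

\subsection{The reduction theorem}
Let $G^\circ$ be the infinite volume analogue of $G(0)$. The analogue of $\widetilde T_0$ built
from it is a convolution on $\Z^d$, with symbol $\overline T_0(k)$. Set
\[
\overline T_t(k)=\overline T_0(k)\big(1-tS\overline T_0(k)\big)^{-1},
\]
and regard $\overline T_t$ as a Fourier multiplier on $\Lambda$. It is symmetric, and it satisfies
$\partial_t\overline T=\overline TS\overline T$ and $\overline T_t\Gamma_t=\hat\rho$. Let
$\varpi=\min(\lambda^{-2}|k|^2,\lambda^2)$, so that $m_t\asymp\varpi/(\eta_t+\varpi)$.

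\begin{Pro}\label{per}
One has
\begin{equation}\label{p0}
\begin{gathered}
\|G^\circ_{0y}\|_2\le C(1+|y|)^{-\frac{d-1}2},\qquad
\sum_ye^{c\lambda^2|y|}\|G^\circ_{0y}\|_2^2\le C\lambda^{-2},\\
\|G^\circ_{00}-M\|_1\le C\lambda^2,
\end{gathered}
\end{equation}
and the operator $T'$ built from $G^\circ$ has norm at most $C\lambda^{-3/2}$. For
$0\le t\le\lambda^2$, $\overline T=\overline T_t(k)$ is well defined. For unit vectors $a,b\in\mathfrak a$ with
$(\hat\rho,a)=(\hat\rho,b)=0$,
\begin{gather}
\|\overline T\|\le\frac C{\eta_t+\varpi},\quad
|(b,\overline Tu)|+|(u,\overline Ta)|\le\frac{C\sqrt\varpi}{\lambda(\eta_t+\varpi)},\quad
|(b,\overline Ta)|\le\frac C{\lambda^2},\label{p1}\\
1-\nu_t(u,\overline Tu)=\ell_t^2\,k\cdot\mathsf A_tk+O(\ell_t^4|k|^4)\quad\text{with }\|\mathsf A_t\|\le C,\label{p2}\\
\eta_t\|\overline T\|\le C(\ell_t|k|)^{-1/4}.\label{p3}
\end{gather}
At $t=\lambda^2$, uniformly for bounded $\ell_t|k|$,
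\begin{equation}\label{p4}
1-\nu_t(u,\overline Tu)=(1+o(1))\frac{k\cdot Dk}{2\lambda^2\eta_*+k\cdot Dk}.
\end{equation}
\end{Pro}

\begin{Th}\label{red}
With overwhelming probability, for all $t\in[0,\lambda^2]$ and all $x,y,a,b$,
\begin{gather*}
\|(G_{xy}(t)-G_{xy}(0))^\wedge\|\le\Theta^{-2},\\
|(b,(\widetilde T_t-\overline T_t)a)|\le\Theta^{-2}\eta_t^{-1}\|a\|_t\|b\|_t .
\end{gather*}
\end{Th}
Both statements are proved in section~\ref{proof}. We first deduce the main results.

\subsection{The local law and the localization length}
Couple the variables so that $\lambda\omega_x=B_x(\lambda^2)$ whenever $|B_x(\lambda^2)|\le1$. With
overwhelming probability, $H(\lambda^2)$ is then the torus version of $H$. On the torus and on
$\R^d$, the Combes--Thomas estimate reads
\[
\|\chi_y(H-E-i\eta_*)^{-1}\chi_0\|_2\le C\eta_*^{-1}e^{-c\eta_*|y|}.
\]
As $\eta_*\ge cL^{-1/3}$, the sites $|y|\ge L^{1/2}$ are negligible in all the sums below. By the
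geometric resolvent identity, the remaining blocks on the torus and on $\R^d$ differ by
$O(e^{-\sqrt L})$. Likewise, $G(0)$ is the periodization of $G^\circ$, so the bounds on $G^\circ$ in
Proposition~\ref{per} hold for $G(0)$.

Theorem~\ref{th1} now follows from \eqref{p0} and the first bound of Theorem~\ref{red}. Apply it with
$\eta_*=e^{-\Theta}$, at all the sites $|\gamma|\le e^\Theta$ and all the energies of an $\eta_*$-net of $I$.
Corollary~\ref{cor} follows from
$1_{[E-\eta_*,E+\eta_*]}(H)\le2\eta_*\im(H-E-i\eta_*)^{-1}$.\qed

\subsection{The diffusion}
At $t=\lambda^2$ we have $c_{xy}=\eta_*^2h_{xy}^2$ and $\nu=\pi n(E)\eta_*$. Up to negligible errors,
$\tilde{\mathsf p}(y)=\frac{\eta_*}\pi\E h_{0y}^2$ is the convolution of $\mathsf p$ with a fixed even probability
measure of bounded support. It suffices to prove Theorem~\ref{th2} for $\tilde{\mathsf p}$. This function
is even. By \eqref{ward} and Theorem~\ref{red}, its mass is $n(E)+o(1)$. Take $f_x=\bar g_x=e^{ik\cdot x}$
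in \eqref{dir} and average. The exceptional event contributes at most $L^Ce^{-c\Theta^2}$, so
\[
\frac1{n(E)}\sum_y\tilde{\mathsf p}(y)(1-\cos k\cdot y)=1-\nu(u,\overline T(k)u)+O(\Theta^{-2}m_t(k))
\]
for $k\in\frac{2\pi}L\Z^d$. Now use \eqref{p4}. Taking $k$ nearest to $\lambda\sqrt{2\eta_*}\,\xi$ gives the first
limit in Theorem~\ref{th2}. Taking $k=\frac{2\pi}L\mathbf e_j$, where $\mathbf e_j$ is a coordinate vector, and
expanding the cosine gives the second.

For Theorem~\ref{th3}, let $\eta_*=1/(2T)$. By Plancherel's theorem,
\[
\mathsf P_T(\gamma)=\frac{\eta_*}\pi\int_\R\E\big\|\chi_\gamma\big(g(E)(H-E-i\eta_*)^{-1}+r_E(H)\big)\chi_0\big\|_2^2\,dE,
\]
where $r_E(s)=(g(s)-g(E))/(s-E-i\eta_*)$. If $\mathsf X$ is the position operator, then
\begin{equation}\label{rem}
\|r_E(H)\chi_0\|_2+\eta_*\||\mathsf X|r_E(H)\chi_0\|_2\le C_g(1+|E|)^{-1}.
\end{equation}
Indeed, by the Helffer--Sj\"ostrand formula, $\|\langle\mathsf X\rangle\phi(H)\chi_0\|_2$ is bounded by a seminorm
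of $\phi$ as a symbol of order $-1$. If $\dist(E,I)\ge1$, apply this to $r_E$. Otherwise, apply it to
$\phi(s)=(g(s)-g(E))/(s-E)$, write $r_E(s)=(1+i\eta_*(s-E-i\eta_*)^{-1})\phi(s)$, and use
$\|[\mathsf X,(H-E-i\eta_*)^{-1}]\|\le C\eta_*^{-2}$. By \eqref{rem}, $r_E$ alone contributes $O(\eta_*)$ to
the mass and $O(T)$ to the second moment. Theorem~\ref{th3} follows from Theorem~\ref{th2} and the
Cauchy--Schwarz inequality.\qed

\section{Proof of Theorem~\ref{red}}\label{proof}

\subsection{The stopping time}
Set
\[
\tau=\Theta^{-6},\quad J=\tau^{-16},\quad N=\tau^{-57},\quad
\eps_1=N^{-4},\quad\delta=\tau^{-5}\eps_1,\quad\eps=\tau\eps_1 .
\]
Then $\delta(NJ)^3=\tau^4$, and our choice of $\kappa$ gives $\lambda^{1/2}\le\tau\eps^2$. Let
$P_t$ be the symmetric kernel $P_t(x,y)=\eta_th_{xy}^2$, and let $D_t=\lfloor N\ell_t\rfloor$. For a
sequence $\phi$, put
\[
\|\phi\|_{(t)}^2=\max_B\frac1{|B|}\sum_{x\in B}\|\phi_x\|^2,
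\]
where $B$ runs over the cubes of side $D_t$. For $s\le t$, $\|\phi\|_{(t)}\le C\|\phi\|_{(s)}$. A set
$A\subset\Lambda$ is \emph{$t$-sparse} if $\|1_A\|_{(t)}^2\le\delta$. Let $t_*\le\lambda^2$ be the infimum of
the times at which one of the following fails.
\begin{description}
\item[(A0)] $|B_x(t)|\le\lambda^{1/2}$ for all $x$.
\item[(A1)] $\|(G_{xy}(t)-G_{xy}(0))^\wedge\|\le\eps$ for all $x,y$.
\item[(A2)] $\|T'_t\|\le\eps_1/\eta_t$.
\item[(A3)] $|(b,(\widetilde T_t-\overline T_t)a)|\le\eps_1\eta_t^{-1}\|a\|_t\|b\|_t$ for all $a,b$.
\item[(A4)] $P_t1_A\le\tau$ on $\Lambda$ for every $t$-sparse $A$.
\end{description}
We shall show that, with overwhelming probability, these inequalities hold for all $t\le t_*$
with their right-hand sides halved. Since all the quantities are right-continuous in $t$, they then
hold up to $\lambda^2$, which proves Theorem~\ref{red}. For (A0) this is the Gaussian tail bound. All
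stochastic integrals below are stopped at $t_*$. The \emph{grid times} are $\lambda^2$ and the times at
which $\eta_0/\eta_t$ is a power of $2$; there are $O(\Theta)$ of them.

\subsection{The a priori bounds}
Let $\mathsf M_t$ be the average over a centered cube of side comparable to $\ell_t/J$, and let
$r_0=\lambda^{-1/2}$. We write $jB$ for the concentric dilate of a cube $B$.

\begin{Le}\label{apriori}
For $t<t_*$, the following bounds hold.
\begin{enumerate}
\item $\|G\|\le C/\eta$, $\sum_yP(x,y)\le C$ and $h_{xy}\le C$. Moreover, $h_{xy}\le C\eps$ if $|x-y|>r_0$,
$\|\mathcal E_x\|_2\le C\eps$, and $\|T-\widetilde T\|\le C\eps/\eta$.
\item $\eta\|[G,f]\|_2^2=\sum_{x,y}P(x,y)|f_x-f_y|^2\le C[f]_t^2$ for every $f$.
\item $\sum_{x\in B,\,y\notin4B}P(x,y)\le C\eps_1|B|$ for every cube $B$ of side $D_t$.
\item $\|P(1-\mathsf M_t)\|\le CJ^{-1/4}$ on $\ell^2(\Lambda)$.
\end{enumerate}
\end{Le}
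\begin{proof}
Let $K=(H_0-E_0+1)^{-1}$. In each Floquet fiber, $K(H_0-E)$ is uniformly invertible, except on
the line $\C\varphi_\theta$ for $\theta$ near $F_E$. On that line we use \eqref{rate}. Thus
$\|\phi\|^2\le C\langle Y\phi,S(\rho)Y\phi\rangle+C\|K(H_0-E)\phi\|^2$. By (A0) and \eqref{W},
\begin{equation}\label{coer}
\|\phi\|^2\le C\eta^{-1}\|\Gamma^{1/2}Y\phi\|^2+C\|K\mathcal H\phi\|^2 .
\end{equation}
Since $\|\Gamma^{1/2}Y\phi\|^2=|\im\langle\phi,\mathcal H\phi\rangle|$, we get $\|G\|\le C/\eta$. Let $Y_y\phi=(Y\phi)_y$.
As $d\le3$, $\|KY_y^*\|_2\le C$. Applying \eqref{coer} to $\mathcal H^{-1}Y_y^*\phi$ and summing over an
orthonormal basis of $\mathfrak h$ gives $\sum_xh_{xy}^2\le C\eta^{-1}\Tr\im G_{yy}+C$. The rest of (1) follows
from (A1), \eqref{p0}, \eqref{W}, and the identity $(T\Gamma)_x=(\im G_{xx})^\wedge$.

Next, let $\Psi$ be a function on $\Lambda^2$ with $\Psi(x,x)=0$. Assume that
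$|\Psi(x',y')-\Psi(x,y)|\le\vartheta_x+\vartheta_y$ when $x',y'$ are within a fixed large distance of $x,y$.
We claim that
\begin{equation}\label{weight}
\sum_{x,y}|\Psi|^2P(x,y)\le C\eta^{-1}\sum_{x,y}|\Psi|^2c_{xy}+C\|\vartheta\|^2 .
\end{equation}
Fix $y$ and interpolate $\Psi(\cdot,y)$ to a function $\Psi_y$ on the torus by a smooth periodic partition
of unity. Since $K\nabla$ is bounded,
\[
\|K[\mathcal H,\Psi_y]\phi\|^2+\|Y\Psi_y\phi-\Psi(\cdot,y)Y\phi\|^2\le C\sum_x(\vartheta_x+\vartheta_y)^2\|Y_x\phi\|^2 .
\]
Also $\|K\Psi_yY_y^*\|_2\le C\vartheta_y$. For $V$ bounded on $\mathfrak h$, apply \eqref{coer} to
$\Psi_y\mathcal H^{-1}Y_y^*V\phi$, and sum over a basis and over $y$. This gives
\[
\sum|\Psi|^2\|G_{xy}V\|_2^2\le C\eta^{-1}\sum|\Psi|^2\|\Gamma^{1/2}G_{xy}V\|_2^2+C\eta^{-1}\|V\|^2\|\vartheta\|^2 .
\]
Use this with $V=1$, transpose, and use it again with $V=\Gamma^{1/2}$. This proves \eqref{weight}.

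For (2), take $\Psi=f_x-f_y$, for which $\|\vartheta\|\le C[f]_t$. By \eqref{dir}, (A3), \eqref{p1} and \eqref{p2},
$\eta^{-1}\sum|\Psi|^2c_{xy}\le C[f]_t^2$.

For (3), let $f,g$ take values in $[0,1]$ and be smooth on the scale $D_t$. Take $g=1$ on $B$ and $g=0$
outside $2B$, and $f=1$ on $3B$ and $f=0$ outside $4B$. For $\Psi=g_x(1-f_y)$, we have
$\|\vartheta\|^2\le C|B|D_t^{-2}\le\eps_1|B|$ and
\[
\sum\Psi^2c_{xy}\le\sum c_{xy}g_x(f_x-f_y)=\tfrac12\sum c_{xy}(g_x-g_y)(f_x-f_y).
\]
In \eqref{dir}, replacing $\widetilde T$ by $\overline T$ costs $C\eps_1|B|$. In the quadratic term of \eqref{p2} we may
replace $k_j$ by $\sin k_j$. The resulting difference operator maps $f$ to a function vanishing on $2B$, so
it does not contribute. The quartic remainder contributes at most $CN^{-4}|B|$.

Finally, $P(x,y)=\eta(1,T_{xy}1)$. By (1) and (A3), $P$ is within $C\eps_1$ of a multiplier obeying \eqref{p3}.
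The symbol of $1-\mathsf M_t$ is $O((\ell|k|/J)^{1/4})$. This proves (4).
\end{proof}

We record two consequences. For each cube $B$, split a sequence into its parts inside and outside
$5B$, and bound the contribution of the outer part by (1) and (3). This gives
\begin{align}
\|P(1-\mathsf M_t)1_A\|_{(t)}^2&\le CJ^{-1/2}\|1_A\|_{(t)}^2+C\eps_1,\label{loc1}\\
\|\eta T'\mathcal E\|_{(t)}^2&\le C(\eps_1^2+\eps_1)\,\eps^2 .\label{loc2}
\end{align}

\subsection{The martingale inequalities}
The first part of the next lemma is a standard form of the noncommutative Khintchine inequality \cite{LP}.

\begin{Le}\label{mart}
Let $X_t=\int_0^t\sum_iX_i(s)\,dB_i(s)$, $t\le t_1$, with adapted integrands.
\begin{enumerate}
\item Let the $X_i$ be Hilbert--Schmidt operators. Assume that $\|\sum X_i^*X_i\|$ and $\|\sum X_iX_i^*\|$ are
at most a deterministic $v(s)$, and that $\sum\|X_i\|_2^2\le L^Cv(s)$. Then
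$\sup_t\|X_t\|^2\le\Theta^2\int_0^{t_1}v$ with overwhelming probability.
\item Let the $X_i$ be vectors in a Hilbert space, with $\langle X\rangle_t=\int_0^t\sum\|X_i\|^2\le L^C$. Then, with
overwhelming probability, $\|X_t\|^2\le\Theta^2(\langle X\rangle_t+L^{-d})$ for all $t$.
\end{enumerate}
\end{Le}
\begin{proof}
In (1), we may assume $X_i=X_i^*$ by passing to $2\times2$ block operators. For $j\ge2$, It\^o's formula and
$\Tr(X_iX^lX_iX^{2j-2-l})\le\Tr(X_i^2X^{2j-2})$ give
\[
\partial_t\E\Tr X^{2j}\le j(2j-1)\,v\,\E\Tr X^{2j-2}.
\]
By induction, $\E\Tr X_t^{2j}\le2L^C(2j\int_0^tv)^j$. Apply Doob's inequality with $j=\lfloor\Theta^2/8\rfloor$.

In (2), by \cite{KaSz}, there is a continuous martingale in $\R^2$ with the same norm and the same quadratic
variation as $X$. So the probability that $\|X_t\|\ge r$ and $\langle X\rangle_t\le v$ for some $t$ is at most
$4e^{-r^2/4v}$. Use this for the dyadic values of $v$ between $L^{-d}$ and $L^C$.
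\end{proof}

\subsection{The operators $T$ and $T'$}
We bound the two errors in \eqref{ric}, and then the propagator of the linearized equation.

\begin{Le}\label{drift}
For $t<t_*$, the operator $R=TS_tT-\widetilde TS\widetilde T+R[G\mathcal EG]$ satisfies
\[
|(b,R^\natural a)|\le C\eps\eta^{-2}\|a\|_t\|b\|_t .
\]
Moreover, $\|R'[G\mathcal EG]\|\le C\eps\eta^{-2}$.
\end{Le}
\begin{proof}
Say that a kernel $r_{xy}\ge0$ has size $\alpha$ if its row and column sums are at most $\alpha$ and
$\sum r_{xy}|f_x-f_y|^2\le\alpha[f]_t^2$ for all $f$. The product of kernels of sizes $\alpha,\alpha'$ has size
$4\alpha\alpha'$. By Lemma~\ref{apriori}, $h_{xy}^2$ has size $C/\eta$. The operators $S_t-S$ and $\eta(T-\widetilde T)$ are
block diagonal, of norm at most $C\eps$.

For $Z=G\mathcal EG$, we have $[Z,f]=[G,f]\mathcal EG+G\mathcal E[G,f]$. As $\|\mathcal E\|\,\|G\|\le C\eps/\eta$, the kernel
$\|Z_{xy}\|_2^2$ has size $C\eps^2\eta^{-3}$. Hence $\|Z_{xy}\|_2h_{xy}$ and $\|R_{xy}\|$ have size $C\eps\eta^{-2}$. The
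first claim follows from \eqref{nat} and the Cauchy--Schwarz inequality, and the second from the Schur test.
\end{proof}

\begin{Le}\label{var}
For $t<t_*$ and every $a$,
\begin{gather*}
\sum_i\sup_{\|b\|_t\le1}|(b,R[GW_iG]^\natural a)|^2\le C\eps^2\eta^{-3}\|a\|_t^2,\\
\sum_i\|R'[GW_iG]a\|^2\le C\eps^2\eta^{-3}\|a\|^2 .
\end{gather*}
\end{Le}
\begin{proof}
Let $\|a\|_t=1$ and $Z=GW_iG$, with $i=(z,j)$. Each half of $R[Z]$ is symmetric. The form of the second half
is the complex conjugate of that of the first, evaluated at $b^*,a^*$. Since taking adjoints preserves the
seminorm, we only treat the first half. For it, \eqref{nat} is a linear combination of the four traces
\[
\Tr\big((b^\perp)^\top V_iG^*\big),\qquad\Tr\big(uV_i[G^*,g]\big),\qquad V_i\in\{Za^\perp,\ [Z,f]u\}.
\]
By the Leibniz rule, we may assume that $V_i=GW_iX$ with $X\in\{Ga^\perp,[G,f]u\}$, or that $V_i=XW_iGu$ with
$X=[G,f]$. In all cases, Lemma~\ref{apriori} and $r_0\le\ell$ give
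\begin{equation}\label{X}
\|X\|_2^2\le C/\eta,\qquad\sum_{|x-y|\le r_0}\|X_{xy}\|_2^2\le Cr_0^d,\qquad\sum_i\|V_i\|_1^2\le C\eta^{-2}.
\end{equation}

Up to a constant, $g=g_1+g_2$, where $g_1$ contains the frequencies $0<|k|\le1/\ell$ and $g_2$ the higher ones.
Then $\|g_2\|\le1$ and
\[
\|g_1\|_\infty^2\le L^{-d}\sum_{k\ne0}(\ell|k|)^{-2}\le C\Theta\lambda^2\eta .
\]
Since $\|[G^*,g_1]\|\le C\|g_1\|_\infty/\eta$, the contribution of $g_1$ is at most $C\Theta\lambda^2\eta^{-3}$.

The contributions of $b^\perp$ and $g_2$ are bounded by a constant times
\[
\sum_{i,x}\big(\|(V_iG^*)_{xx}\|_1^2+\|(G^*uV_i)_{xx}\|_1^2\big).
\]
By \eqref{ward}, this is bounded by sums $C\sum_{x,z}\|A_{xz}\|_2^2\|A'_{zx}\|_2^2$, where $(A,A')$ is one of
\[
(G,\,XG^*),\qquad(G^*uX,\,Gu),\qquad(\nu^{-1}\im G,\,X),\qquad(X,\,\nu^{-1}\im G).
\]
For $|x-z|>r_0$ we have $h_{xz}\le C\eps$, so these terms sum to at most $C\eps^2\eta^{-2}\|X\|_2^2$. The terms with
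$|x-z|\le r_0$ sum to at most $Cr_0^d\eta^{-2}$. For the last two pairs this is \eqref{X}. For the first, use
$\|(XG^*)_{zx}\|_2^2\le C\eta^{-1}\sum_y\|X_{zy}\|_2^2$, and similarly for the second. As
$\Theta\lambda^2+r_0^d\eta\le C\eps^2$, the first claim follows.

For $R'$, the pairs are $(G,(Ga)G)$ and $(G(aG),G)$. They are bounded like the first two pairs above.
\end{proof}

Define
\[
U_{s,t}=(1-sS\overline T_0)(1-tS\overline T_0)^{-1}=1+(t-s)S\overline T_t .
\]
Then $U_{s,t}^{-1}=U_{t,s}$ and $\partial_sU_{s,t}=-S\overline T_sU_{s,t}$.

\begin{Le}\label{prop}
If $\eta_s\ge\eta_t/2$, then $\eta_s^{-1/2}\|U_{s,t}a\|_s\le C\eta_t^{-1/2}\|a\|_t$.
\end{Le}
\begin{proof}
We work at fixed $k$, with $a=fu_t+a^\perp$. Write $\overline T_ta=\alpha\hat\rho+r$, where $\alpha=(u_t,\overline T_ta)$. Since
$(t-s)S\hat\rho=\nu_su_s-\nu_tu_t$,
\[
U_{s,t}a=\alpha\nu_su_s+(f-\alpha\nu_t)u_t+a^\perp+(t-s)Sr .
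\]
As $(u_t,r)=0$, the bounds \eqref{p1} and \eqref{p2} give
\begin{gather*}
|\alpha|\le C\,\frac{|f|+\lambda^{-1}\sqrt\varpi\,\|a^\perp\|}{\eta_t+\varpi},\qquad
\|r\|\le\frac{C\sqrt\varpi\,|f|}{\lambda(\eta_t+\varpi)}+\frac{C\|a^\perp\|}{\lambda^2},\\
|f-\alpha\nu_t|\le C\big(m_t|f|+\|a^\perp\|\big).
\end{gather*}
Now use $\nu_s\sqrt{m_s}\le C\sqrt{\eta_s\varpi}$, $|t-s|\le\eta_s$ and $\eta_s,\eta_t\le2\lambda^2$. Each of
$|\alpha|\nu_s\sqrt{m_s}$, $|f-\alpha\nu_t|$ and $|t-s|\,\|r\|$ is then at most
$C(\eta_s/\eta_t)^{1/2}(\sqrt{m_t}\,|f|+\|a^\perp\|)$.
\end{proof}

We can now improve (A3). Let $\mathcal D=\widetilde T-\overline T$. Let $t\le t_*$, and let $t'$ be the first grid time
with $t'\ge t$. By \eqref{dT} and \eqref{ric},
\[
d\big(U_{s,t'}^\top\mathcal D_sU_{s,t'}\big)=U_{s,t'}^\top\Big[(\mathcal D_sS\mathcal D_s+R^\natural)\,ds
-\sum_iR[GW_iG]^\natural dB_i\Big]U_{s,t'} .
\]
We integrate over $[0,t]$, and regard all the terms as symmetric forms on the Hilbert space
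$\ell^2(\Lambda;\mathfrak a)/\C u_{t'}$ with the norm $\|\cdot\|_{t'}$.

The operator $\mathcal D_0$ annihilates $u_0$ and comes only from the periodization. So the initial term is
$O(e^{-\sqrt L})$. By (A3), $\|\mathcal D_sa\|\le C\eps_1\eta_s^{-1}\|a\|_s$. By Lemmas~\ref{drift} and~\ref{prop}, the drift
term has norm at most
\[
C\int_0^t(\eps_1^2+\eps)\,\eta_s^{-2}\,\frac{\eta_s}{\eta_{t'}}\,ds\le C\Theta(\eps_1^2+\eps)/\eta_{t'} .
\]
By Lemmas~\ref{var} and~\ref{prop} and by symmetry, Lemma~\ref{mart}(1) applies to the martingale with
$v(s)=C\eps^2\eta_s^{-1}\eta_{t'}^{-2}$. Its Hilbert--Schmidt hypothesis holds because $X\mapsto AXA'$ has
Hilbert--Schmidt norm $\|A\|_2\|A'\|_2$, and all the other factors are polynomial in $L$. So the martingale is at
most $C\Theta^{3/2}\eps/\eta_{t'}$, with overwhelming probability, for all $t$ at once. Evaluate the forms at
$U_{t',t}a$ and $U_{t',t}b$, and use Lemma~\ref{prop} again. We obtain (A3) with $\eps_1$ replaced by
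$C(\Theta\eps_1^2+\Theta^{3/2}\eps)\le\eps_1/2$.

For (A2), we integrate the equation for $T'$ directly. Proposition~\ref{per} and Lemmas~\ref{mart}--\ref{var} give
\[
\eta_t\|T'_t\|\le C(\lambda^{1/2}+\eps_1^2+\Theta\eps)\le\eps_1/2 .
\]

\subsection{The sparse sets}
Let $\mathcal N_{xy}(t)=-\int_0^t\sum_i((GW_iG)_{xy})^\wedge dB_i$. By Lemma~\ref{mart}(2), with overwhelming probability,
\begin{equation}\label{N}
\|\mathcal N_{xy}(t)-\mathcal N_{xy}(s)\|^2\le C\Theta^2\Big(\int_s^t\eta_r^{-2}P_r^2(x,y)\,dr+L^{-d}\Big)
\end{equation}
for all $x,y$, all grid times $s$ and all $t\in[s,t_*]$. Here $P_r^2$ is the matrix square.

Let $t\le t_*$ and let $A$ be $t$-sparse. Let $s$ be the last grid time with $\eta_s\ge\Theta^7\eta_t$, or $s=0$ if there
is none. For $r\in[s,t]$, put $j_r=\eta_r/\eta_t$. Then $j_r\le2\Theta^7$, so $j_r^{3/2}\le\tau^{-2}$. We claim that
\begin{equation}\label{two}
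P_r^21_A\le Cj_r^{3/2}\tau^2\qquad\text{for }s\le r<t .
\end{equation}
First, $\|1_A\|_{(r)}^2\le Cj_r^{3/2}\delta$. Splitting $A$ cube by cube, we write it as a union of at most $Cj_r^{3/2}$
sets that are $r$-sparse. By (A4), $P_r1_A\le Cj_r^{3/2}\tau$ everywhere. Second,
\[
\mathsf M_r1_A\le C\delta(NJ)^3j_r^{3/2}\le C\tau^2 .
\]
Third, by \eqref{loc1}, the set $A'=\{|P_r(1-\mathsf M_r)1_A|>\tau^2\}$ satisfies
\[
\|1_{A'}\|_{(r)}^2\le C\tau^{-4}\big(J^{-1/2}\tau^{-2}\delta+\eps_1\big)\le C\tau\delta .
\]
So $A'$ is $r$-sparse, and $P_r1_A\le C\tau^2$ outside $A'$. Applying $P_r$ once more, and using (A4) for $A'$,
proves \eqref{two}.

Now integrate \eqref{ito} from $s$ to $t$. A row of the drift term has Hilbert--Schmidt norm at most
$C\int_s^t\eps\eta_r^{-3/2}dr\le C\eps\eta_t^{-1/2}$. By \eqref{N} and \eqref{two},
\[
P_t1_A\le C\Big(\frac{\eta_t}{\eta_s}P_s1_A+\Theta^{11/2}\tau^2+\Theta^2\eta_t+\eps^2\Big).
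\]
The last three terms are $o(\tau)$. If $\eta_s\ge\Theta^7\eta_t$, so is the first. Otherwise $s=0$, and we use \eqref{p0}
inside and outside the cube of side $D_t$ centered at $x$:
\[
P_01_A(x)\le C\lambda^2(\delta D_t^d)^{1/d}+Ce^{-cN}\le C(\delta N^3\tau^{-2})^{1/3}+Ce^{-cN}=o(\tau).
\]
Thus (A4) holds with $\tau/2$.

\subsection{The blocks of $G$}
Fix $x$ and $t<t_*$. The set $\{z:h_{xz}^2>\lambda\}$ has at most $C/(\lambda\eta)$ points. Since $\eta D_t^d\ge\lambda^{-2}$, it
is $t$-sparse. We treat separately the sites with $|z-x|\le r_0$, those with $h_{xz}^2\le\lambda$, and the others. This gives
\[
\sum_zh_{xz}^4\le C\big(r_0^d+\lambda/\eta+\eps^2\tau/\eta\big).
\]
The same bound holds for $\eta^{-2}P^2(x,y)$, by the Cauchy--Schwarz inequality. Its time integral is at most
$C\Theta\tau\eps^2$. By \eqref{N},
\begin{equation}\label{N2}
\|\mathcal N_{xy}(t)\|\le C\Theta^{-3/2}\eps\qquad\text{for }t\le t_* .
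\end{equation}

It remains to bound the drift. Let $\phi_z=\int_0^t\|(T'_s\mathcal E(s))_z\|\,ds$. By \eqref{ito}, \eqref{W}, \eqref{p0} and
\eqref{N2},
\[
\|\mathcal E_z(t)\|_2\le C(\Theta^{-3/2}\eps+\phi_z).
\]
By \eqref{loc2}, $\|\phi\|_{(t)}^2\le C\Theta^2\eps_1\eps^2$. Since $\Theta^2\eps_1\tau^{-2}=o(\delta)$, the set $\{\phi>\tau\eps\}$ is
$t$-sparse. On this set we use $\|\mathcal E_z\|_2\le C\eps$ and (A4). Therefore
\[
\|(G\mathcal EG)_{xy}\|_1\le\eta^{-1}\max_{x'}\sum_zP(x',z)\|\mathcal E_z\|_2\le C\Theta^{-3/2}\eps/\eta .
\]
Integrating in time and adding \eqref{N2}, we get (A1) with $C\Theta^{-1/2}\eps\le\eps/2$. This proves
Theorem~\ref{red}.\qed

\subsection{The proof of Proposition~\ref{per}}\label{periodic}
\subsubsection{The periodic resolvent}
By \eqref{W}, $\mathcal H_0$ differs from $H_0-E$ by a periodic operator of finite range and of norm $O(\lambda^2)$. Write
$G^\circ_{xy}=(2\pi)^{-d}\int e^{i\theta\cdot(x-y)}G^\circ(\theta)\,d\theta$. Away from $F=F_E$, the symbol is analytic and
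uniformly bounded in Hilbert--Schmidt norm. In a fixed complex neighborhood of $F$, the perturbation theory of a
simple eigenvalue gives
\begin{equation}\label{pole}
G^\circ(\theta)=\frac{\Pi(\theta)}{e(\theta)-E-\lambda^2\sigma(\theta)}+O(1),
\end{equation}
where $\Pi$, $\sigma$ and the remainder are analytic and uniformly bounded, and $\Pi$ has rank one. For real $\theta$,
$\Pi=|\psi_\theta\rangle\langle\psi_\theta|+O(\lambda^2)$ and $\im\sigma=\beta+o(1)$. By \eqref{rate}, we may assume that
$\im\sigma\ge c$ in the whole neighborhood.

Let $\Delta_\theta=\dist(\theta,F)+\lambda^2$. Then $\|G^\circ(\theta+i\theta')\|_2\le C/\Delta_\theta$ for $|\theta'|\le c\lambda^2$. Plancherel's
theorem gives the second bound in \eqref{p0}.

For the first bound, localize near $F$ and write the inverse of the denominator as
$i\int_0^\infty e^{-is(e-E)}e^{is\lambda^2\sigma}ds$. The last factor and all its derivatives $\partial_\theta^j(s\partial_s)^l$ are uniformly
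bounded. Outside the region $s\asymp|y|$, the phase is non stationary in $\theta$. In that region, put $s=|y|s'$. The
curvature of $F$ does not vanish, so the critical points in $(\theta,s')$ are non degenerate. Stationary phase in $d+1$
variables gives the bound $C|y|^{1-(d+1)/2}$.

Next, deform the torus of integration into $\theta-ic\,\chi(\theta)\nabla e(\theta)$, where $\chi\ge0$ is a cutoff equal to $1$ near
$F$. This makes $\im e$ negative, so no pole is crossed. On the new contour, $G^\circ$ and the symbol of the unperturbed
resolvent are bounded. By the resolvent identity, they differ by $O(\lambda^2)$ in trace norm. This proves the existence
of $M$ and the third bound in \eqref{p0}.

\subsubsection{The symbols at time zero}
The operators $T$ and $T'$ built from $G^\circ$ have the symbols
\[
a\mapsto\int\big(G^\circ(\theta+k)aG^\circ(\theta)^*\big)^\wedge\frac{d\theta}{(2\pi)^d},\qquad
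a\mapsto\int\big(G^\circ(\theta+k)aG^\circ(\theta)\big)^\wedge\frac{d\theta}{(2\pi)^d}.
\]
By \eqref{p0}, $\overline T_0(k)$ differs from the first by $O(1)$. Both are bounded by a constant times
\begin{equation}\label{cross}
\int\frac{d\theta}{\Delta_\theta\Delta_{\theta+k}}\le C\lambda^{-2}(\lambda^2/|k|)^{1/4}.
\end{equation}
To prove \eqref{cross}, we may assume that $\Delta_\theta\le\Delta_{\theta+k}$ and that $\theta$ is near $F$. Let $\theta'$ be the nearest
point of $F$. The integrand is at most $C\Delta_\theta^{-7/4}\dist(\theta'+k,F)^{-1/4}$. So it suffices to show that
\[
\int_F\dist(\theta'+k,F)^{-1/4}\,d\mu(\theta')\le C|k|^{-1/4}.
\]
Consider the functions $(e(\cdot+k)-E)/|k|$ on $F$, together with their limits $\hat k\cdot\nabla e$, $|\hat k|=1$, as $k\to0$. The
limits have only simple zeros, by (H.1.1). At a multiple zero with $k\ne0$, the normals at $\theta'$ and $\theta'+k$ are
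parallel, hence opposite by (H.1.1). The Hessian there is a multiple of the sum of the two second fundamental
forms, so it is definite. By compactness, the set where such a function is smaller than $r$ in modulus has measure
$O(r^{1/2})$. This proves \eqref{cross}.

For $|k|\le c$, the contour deformation above shows that the symbol of $T'$ is $O(1)$. With \eqref{cross}, this gives
$\|T'\|\le C\lambda^{-3/2}$.

Put $\mathsf B(\xi)=\lambda^2\overline T_0(\lambda^2\xi)$. By \eqref{p0}, it is analytic and bounded for $|\im\xi|\le c$, and it is
$O(|\xi|^{-1/4})$ for real $\xi$. Insert \eqref{pole}, rescale $e-E$ by $\lambda^2$, and integrate by residues. By dominated
convergence, locally uniformly in $\xi$,
\[
\mathsf B(\xi)\to\mathsf B_0(\xi)=\mathcal R^*\frac{2\pi}{2\beta+i\xi\cdot\nabla e}\,\mathcal R ,
\]
where $\mathcal R:\mathfrak a\to L^2(\mu)$ is given by $(\mathcal Ra)(\theta)=\langle\psi_\theta,a\psi_\theta\rangle$.

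\subsubsection{The solution of the Riccati equation}
Let $\mathsf s=t/\lambda^2$, $\alpha=\eta_t/\lambda^2$ and $\mathsf T=\mathsf B(1-\mathsf sS\mathsf B)^{-1}$. Thus $\mathsf T(\xi)=\lambda^2\overline T_t(k)$ for
$k=\lambda^2\xi$, and $|\xi|=\sqrt\alpha\,\ell_t|k|$. By symmetry, $\mathsf T(\xi)^\top=\mathsf T(-\xi)$.

The operator $\mathcal RS\mathcal R^*$ has the kernel $w$. So the nonzero eigenvalues of the compact operator $S\mathsf B_0(\xi)$ are
those of $2\pi(2\beta+i\xi\cdot\nabla e)^{-1}w$, with the same multiplicities. At $\xi=0$, this is a self-adjoint Markov operator
on $L^2(\beta\mu)$ with an almost everywhere positive kernel, and $1$ is a simple eigenvalue. For real $\xi\ne0$, it is
multiplied by a function of modulus less than $1$ almost everywhere, so its spectral radius is less than $1$.

Hence, outside any neighborhood of $(\mathsf s,\xi)=(1,0)$, the operator $1-\mathsf sS\mathsf B$ is uniformly invertible for small
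$\lambda$. There, \eqref{p1}--\eqref{p3} follow from the bounds on $\mathsf B$, from analyticity, from the evenness of
$(u,\mathsf Tu)$, and from $\mathsf T(0)u=\lambda^2\hat\rho/\nu_t$.

Near $(1,0)$, let $\zeta(\xi)$ be the eigenvalue of $S\mathsf B(\xi)$ close to $1$, and put $\mathsf d=1-\mathsf s\zeta$. Then
\[
\mathsf T=\mathsf N/\mathsf d+O(1),
\]
where $\mathsf N$ has rank one, and $\mathsf N$ and the remainder are analytic and bounded. In the limit $\lambda\to0$, the right and
left eigenvectors at $\xi=0$ are $S\hat\rho$ and $\hat\rho$, and $\mathsf N(0)=\hat\rho\otimes\hat\rho/(\hat\rho,S\hat\rho)$. Pairing the identity
$(1-\mathsf sS\mathsf B(0))\Gamma_0=\Gamma_t$ with the left eigenvector shows that $\mathsf d\ne0$ at $\xi=0$.

As $(\hat\rho,u)=1$, the function $\mathsf q=1/(u,\mathsf Tu)$ is analytic, even and bounded near $0$. Moreover,
$|\mathsf q|\asymp|\mathsf d|$ and $\mathsf q(0)=\nu_t/\lambda^2$. In the limit $\mathsf s=1$, $\lambda=0$, its Hessian at $0$ equals that of
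$(\hat\rho,S\hat\rho)\,\mathsf d$. So this Hessian does not depend on $u$, and we compute it with $u=1/(\pi n)$, where $n=n(E)$. In
this limit $\mathsf T=2\pi\mathcal R^*(\mathcal L+i\xi\cdot\nabla e)^{-1}\mathcal R$. The Schur complement on the constants gives
\[
\langle1,(\mathcal L+i\xi\cdot\nabla e)^{-1}1\rangle=\frac n{\xi\cdot D\xi+O(|\xi|^3)}.
\]
Therefore
\[
\mathsf q(\xi)=\frac{\nu_t}{\lambda^2}+\frac{\pi n}2\,\xi\cdot D'\xi+O(|\xi|^4),\qquad
D'\to D\quad\text{as }(\mathsf s,\lambda)\to(1,0).
\]
In particular, $|\mathsf d|\asymp\alpha+|\xi|^2$ for real $\xi$. This shows that $\mathsf T$ is well defined, and it gives
\eqref{p2}--\eqref{p4} and the first bound in \eqref{p1}.

Finally, let $a,b$ be as in \eqref{p1}. The bounded analytic functions $\mathsf d\,(b,\mathsf Tu)$ and $\mathsf d\,(u,\mathsf Ta)$ vanish at
$\xi=0$, which gives the second bound. It follows that $(b,\mathsf Nu)$ and $(u,\mathsf Na)$ are $O(|\xi|+\alpha)$. Since $\mathsf N$ has rank
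one,
\[
(b,\mathsf Na)=\frac{(b,\mathsf Nu)(u,\mathsf Na)}{(u,\mathsf Nu)}=O(|\mathsf d|).
\]
This is the third bound, and Proposition~\ref{per} is proved.\qed

\end{document}
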